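# Product Formulae of Polylogarithmic Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_1,\dots,A_d$ be elements of a Banach algebra whose norms sum to at most one. A product formula approximates $\exp(A_1+\dots+A_d)$ by a product of factors $\exp(aA_j)$, with real coefficients that do not depend on the $A_j$. The formulae of Suzuki reach accuracy $\varepsilon$ with $d\exp(O(\sqrt{\log(1/\varepsilon)}))$ factors. We prove that $d\,(\log(1/\varepsilon))^{O(1)}$ factors suffice, which is optimal up to the exponent. We also construct formulae of exact order $n$ with at most $d\,n^{\log_2n+6}$ factors, although the number of order conditions is exponential in $n$. Both constructions rest on an idea from the theory of signature kernels: a reweighting of the levels of a graded series is an average of its dilations. As an application, we show that a product formula simulates any Hamiltonian on $n$ qubits with a bounded-degree interaction graph in depth $t\,\mathrm{polylog}(nt/\varepsilon)$, without ancillary qubits.

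**Keywords:** Product formulae, splitting methods, the signature, moment problems, Gaussian quadrature, Hamiltonian simulation

## 1. Introduction

It is often easy to exponentiate each of several operators $A_1,\dots,A_d$ and hard to exponentiate their sum. The standard remedy, associated with Lie and Trotter [20], is an approximation
$$e^{A_1+\dots+A_d}\approx e^{a_1A_{j_1}}e^{a_2A_{j_2}}\cdots e^{a_KA_{j_K}},\tag{1.1}$$
in which the indices and the real coefficients are chosen without knowledge of the operators. The product is unitary, or symplectic, whenever its factors are. This accounts for its place in geometric integration [4, 17] and in quantum simulation [14]. We study how quickly $K$ must grow with the accuracy required.

One measure of accuracy is the *order*, the degree up to which the two sides of (1.1) agree as formal series. Suzuki [19] and Yoshida [22] obtained every order $n$ with $K$ exponential in $n$. Such growth looks natural, because for $d=2$ the coefficients must satisfy on the order of $2^n/n$ polynomial equations.

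A second measure is the error $\varepsilon$ in norm. By optimising the order of Suzuki's formulae, Berry, Ahokas, Cleve and Sanders [2] showed that
$$K=\tau\exp\big(O(\sqrt{\log(\tau/\varepsilon)})\big)\tag{1.2}$$
suffices for a fixed number of skew-adjoint operators of total norm $\tau$. Later work refined the dependence on the operators [6, 7]. As far as we know, neither the exponential growth in $n$ nor the form of the dependence on $\varepsilon$ in (1.2) has been improved.

A cost polynomial in $\log(1/\varepsilon)$ has been reached by leaving the class (1.1). The algorithms of [3, 15] use ancillary qubits and controlled operations. Multi-product formulae [8, 9, 16] take linear combinations of products, and [21] extrapolates measured expectation values. We show that the products (1.1) already achieve such a cost. Corollary 5.2 replaces (1.2) by
$$K=O\big(d\,\tau\log^{C}(\tau/\varepsilon)\big)\tag{1.3}$$
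for an absolute constant $C$. Theorem 3.4 gives exact order $n$ with $K\le d\,n^{\log_2n+6}$.

Formally, the left side of (1.1) is the signature of a diagonal segment in $\mathbb R^d$, and the right side is that of a path moving parallel to the axes. We borrow the central idea of Cass, Lyons and Xu [5] on signature kernels. If $\delta_\lambda$ multiplies the $k$th level of a graded series by $\lambda^k$, then
$$\int\delta_\lambda a\,\mu(d\lambda)=\sum_k\phi(k)a_k,\qquad\text{where }\phi(k)=\int\lambda^k\mu(d\lambda).\tag{1.4}$$
A prescribed weight $\phi$ can therefore be realised by solving a moment problem, and quadrature reduces the integral to a finite sum. A dilated product formula is again a product formula, and (1.4) imposes one condition on each level, whatever its dimension.

The difficulty is that (1.4) is a sum, and we may only multiply. If all the weights in $\mu$ are $\pm1$, then multiplying series close to the identity imitates the sum well enough to double the order. This leads to Theorem 3.4.

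To reach (1.3) we use a second feature of (1.4). When $\phi$ vanishes below level $m$, spreading $\mu$ over an interval $\Lambda$ times longer reduces its weights by a factor $\Lambda^{-m}$. An error beginning at level $m$ can then be written as the tangent to a curve of products whose coefficients move *exponentially slowly*. Exponentiating this tangent is the original problem again, but with a much smaller step, so a lower order suffices. The cost $T(r)$ of accuracy $\eta^r$ at step size $\eta$ turns out to satisfy an inequality of the form
$$T(r)\le C+C\sum_jm_j^{C}\,T(2r/m_j),\qquad m_j=4^{2^j},$$
and this forces polynomial growth.

Several ingredients are classical. Successive exponential corrections go back to Fer [12] and the Zassenhaus formula. The integral of the defect used in Section 3 is familiar from error estimation [1], and order doubling by *randomised* corrections appears in [10]. Section 4 uses the Dynkin operator and the Richardson extrapolation that underlies multi-product formulae [9].

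In the final section we consider two further matters.

1. We give lower bounds, which show that (1.3) is optimal in $\varepsilon$ up to the value of $C$. For exact order we prove only a quadratic lower bound, and we do not decide whether polynomially many factors suffice there.
2. For local Hamiltonians we replace $\tau$ by a quantity independent of the number of qubits. On any graph of bounded degree this gives the scaling which Haah, Hastings, Kothari and Low [13] obtained on Euclidean lattices using ancillas.

Our exponents are large and have not been optimised. The results are asymptotic, and we do not propose the formulae for practical use.

## 2. Background on Compositions and Dilations

Our argument will be applied to its own output, so we work with a general curve through the identity in place of $h\mapsto e^{hA_1}\cdots e^{hA_d}$.

Let $\mathcal A$ be the algebra of real formal series in non-commuting variables $z_1,z_2,\dots$, where $z_k$ has degree $k$. We write $a_k$ for the component of $a$ of degree $k$, and $a\equiv_m b$ if $a_k=b_k$ for all $k<m$. The dilation $\delta_\lambda a=\sum\lambda^ka_k$ is a homomorphism, and $Da=\sum ka_k$ is a derivation. We put
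$$\Psi(h)=1+\sum_{k\ge1}h^kz_k,$$
so that $\delta_\lambda\Psi(h)=\Psi(\lambda h)$.

**Definition 2.1.** A *composition* is an expression
$$w=\Psi(h_1)^{\sigma_1}\cdots\Psi(h_\ell)^{\sigma_\ell},\qquad h_i\in\mathbb R,\quad\sigma_i=\pm1.$$
It has $\#w=\ell$ *stages* and *total step* $L(w)=\sum|h_i|$. It is *$\eta$-admissible* if $\eta|h_i|\le1/4$ for every $i$.

We also write $w$ for the value of this expression in $\mathcal A$. Products, inverses and real dilations of compositions are compositions. For another curve $G$, we write $w[G]=G(h_1)^{\sigma_1}\cdots G(h_\ell)^{\sigma_\ell}$. If $G(h)=e^{hA_1}\cdots e^{hA_d}$, then $w[G]$ is a product formula with $d\,\#w$ factors. It has order at least $n$ when $w\equiv_{n+1}e^{z_1}$.

Let $\|a_k\|$ be the sum of the absolute values of the coefficients of $a_k$, and define
$$\|a\|_\eta=\sum_{k\ge0}\eta^k\|a_k\|.$$
The series of finite norm form a Banach algebra $\mathcal A_\eta$. All our Banach algebras have a unit of norm one. From the definition,
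$$\|a\|_\eta\le(\eta/\xi)^m\|a\|_\xi\qquad\text{if }a\equiv_m0\text{ and }\eta\le\xi.\tag{2.1}$$

**Lemma 2.2.** *Let $w$ be a composition and let $\eta>0$.*

1. *If $\eta L(w)\le1/4$, then $\|w-1\|_\eta\le e^{2\eta L(w)}-1<1$. This remains true for complex $h_i$.*
2. *Let $G(h)=1+\sum_{k\ge1}h^kG_k$ take values in a Banach algebra, with $\|G_k\|\le\eta^k$. If $w$ is $\eta$-admissible, then*
$$\|w[G]-e^{G_1}\|\le\|w-e^{z_1}\|_\eta.$$

*Proof.* If $x=\eta|h|\le1/4$, then $\|\Psi(h)-1\|_\eta=x/(1-x)$, and the Neumann series gives $\|\Psi(h)^{-1}-1\|_\eta\le x/(1-2x)$. Both are at most $2x$, and item 1 follows by submultiplicativity.

For item 2, the substitution $z_k\mapsto G_k$ extends to a contractive homomorphism on $\mathcal A_\eta$. Each $\Psi(h_i)$ is invertible in $\mathcal A_\eta$ and is sent to $G(h_i)$, while $e^{z_1}$ is sent to $e^{G_1}$. ∎

## 3. Representing Weights by Dilations

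We solve two truncated moment problems, one with small weights and one with unit weights. Throughout, $T_l$ is the Chebyshev polynomial of the first kind of degree $l$.

### 3.1. Small Weights

**Lemma 3.1.** *Let $\lambda_1,\dots,\lambda_N\in(-1,1)$ be the zeros of $T_N$. For $0\le k<N$ there are real numbers $\mu_{k,i}$ with $|\mu_{k,i}|\le2N^k$ such that, for all $a\in\mathcal A$ and $\Lambda>0$,*
$$\Lambda^{-k}\sum_{i=1}^N\mu_{k,i}\,\delta_{\Lambda\lambda_i}a\equiv_Na_k.\tag{3.1}$$

*Proof.* Gauss–Chebyshev quadrature is exact in degrees below $2N$. Applying it to the Chebyshev coefficients of a polynomial $P$ of degree less than $N$ gives
$$P(x)=\sum_{i=1}^NP(\lambda_i)\,\frac1N\Big(1+2\sum_{l=1}^{N-1}T_l(\lambda_i)T_l(x)\Big).$$
Let $\mu_{k,i}$ be the coefficient of $x^k$ in the polynomial multiplying $P(\lambda_i)$. Taking $P(x)=x^l$ with $l<N$ shows that $\sum_i\mu_{k,i}\lambda_i^l$ is $1$ for $l=k$ and $0$ otherwise. This is (3.1).

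We have $|T_l(0)|\le1$ and $|T_l'(0)|\le l$, and Chebyshev's differential equation gives $T_l^{(k+2)}(0)=(k^2-l^2)T_l^{(k)}(0)$. Hence $|T_l^{(k)}(0)|\le l^k$, and the bound on $\mu_{k,i}$ follows. ∎

### 3.2. Unit Weights

The next proof adapts Chebyshev's device of finding equally weighted nodes as the roots of a polynomial with prescribed power sums.

**Lemma 3.2.** *If $|\omega|\le1/(2m)$, there are $u_1,\dots,u_{2m}\in(-1,1)$ such that*
$$\sum_{i=1}^{2m}\big(P(u_i)-P(-u_i)\big)=\omega P'(0)$$
*for every polynomial $P$ of degree less than $2m$.*

*Proof.* Put $N=2m$ and
$$f(y)=\sum_{k=1}^{N-1}T_k'(0)\frac{y^k}k=y-y^3+\dots\pm y^{2m-1}.$$
Write $e^{-\omega f(y)}=\sum F_ky^k$. Then $F_0=1$ and $\sum_{k\ge1}|F_k|\le e^{m|\omega|}-1<1$. The polynomial $Q=\sum_{k<N}F_kT_{N-k}$ therefore alternates in sign at the $N+1$ extremal points of $T_N$. So it has $N$ roots $u_i$ in $(-1,1)$.

Its leading coefficient is $2^{N-1}$. With $x=(y+y^{-1})/2$ we obtain
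$$\prod_i(1-2u_iy+y^2)=2y^NQ(x)=\sum_{k<N}F_k(y^k+y^{2N-k})=e^{-\omega f(y)}+O(y^N).$$
Take logarithms and use $\log(1-2uy+y^2)=-2\sum_{k\ge1} T_k(u)y^k/k$. This gives $2\sum_iT_k(u_i)=\omega T_k'(0)$ for $1\le k<N$, which proves the assertion for odd $P$. For even $P$ both sides vanish. ∎

### 3.3. Formulae of Exact Order

**Proposition 3.3.** *Let $m\ge2$, and let $U$ be a composition with $U\equiv_me^{z_1}$. There is a composition $\tilde U\equiv_{2m}e^{z_1}$ with $\#\tilde U\le24m^2\,\#U$.*

*Proof.* Write $U_t=\delta_tU$ and
$$\Delta(t,s)=U_tU_sU_{t+s}^{-1}.$$
Then $\Delta(t,s)\equiv_m1$, and its component of degree $k$ is a polynomial of degree at most $k$ in $(t,s)$. Since $\partial_s\Delta(t,0)=(U_tz_1-\partial_tU_t)U_t^{-1}$, we have
$$\partial_t\big(U_te^{-tz_1}\big)=-\partial_s\Delta(t,0)\,U_te^{-tz_1}\equiv_{2m}-\partial_s\Delta(t,0).$$
It follows that
$$Ue^{-z_1}\equiv_{2m}1-R,\qquad\text{where }R=\int_0^1\partial_s\Delta(t,0)\,dt\equiv_m0.$$

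Let $t_j$ and $\omega_j>0$ be the nodes and weights of the $m$-point Gauss–Legendre rule on $[0,1]$. This rule is exact in degrees below $2m$. Divide $\omega_j$ into $\lceil2m\omega_j\rceil$ equal parts, apply Lemma 3.2 to each part, and let $\mathcal U_j$ be the resulting list of points. Define
$$\Pi=\prod_{j=1}^m\prod_{u\in\mathcal U_j}\Delta(t_j,u)\Delta(t_j,-u)^{-1}.$$
The product of two series that vanish below degree $m$ vanishes below degree $2m$. Hence
$$\Pi-1\equiv_{2m}\sum_j\sum_{u\in\mathcal U_j}\big(\Delta(t_j,u)-\Delta(t_j,-u)\big)\equiv_{2m}\sum_j\omega_j\,\partial_s\Delta(t_j,0)\equiv_{2m}R.$$
Thus $\tilde U=\Pi U\equiv_{2m}e^{z_1}$.

As $\sum\omega_j=1$, the lists contain at most $2m(3m-1)$ points in all. Moreover
$$\Delta(t,u)\Delta(t,-u)^{-1}=U_t\big(U_uU_{t+u}^{-1}U_{t-u}U_{-u}^{-1}\big)U_t^{-1},$$
and the outer factors cancel between consecutive points of one list. So $\tilde U$ uses at most $8m(3m-1)+2m+1\le24m^2$ dilations of $U^{\pm1}$. ∎

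**Theorem 3.4.** *For every $n\ge1$ there is a composition $U\equiv_{n+1}e^{z_1}$ with $\#U\le n^{\log_2n+6}$. Consequently there is a real product formula of order at least $n$ in $d$ operators with at most $d\,n^{\log_2n+6}$ factors.*

*Proof.* Let $s=\lfloor\log_2n\rfloor$. Start from $\Psi(1)\equiv_2e^{z_1}$ and apply Proposition 3.3 with $m=2,4,\dots,2^s$. The result agrees with $e^{z_1}$ below degree $2^{s+1}>n$. It has at most $24^s2^{s(s+1)}\le n^{\log_2n+6}$ stages. ∎

## 4. Representing Errors as Tangents

Doubling needs $\log_2n$ rounds, and their polynomial costs multiply. We now show that the order can be *squared* at polynomial cost, if we are allowed the exponential of the tangent to a curve of compositions. Section 5 will remove these exponentials.

### 4.1. Variations

For a composition $w$ we put $\Theta(w)=(Dw)w^{-1}$. This form of the Dynkin operator commutes with dilations.

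**Definition 4.1.** A *variation* is a family
$$\Gamma(\theta)=\prod_{i}(\delta_{1+c_i\theta}w_i)\,w_i^{-1}$$
specified by finitely many compositions $w_i$ and real numbers $c_i$. Its *speed* is $\max|c_i|$, and its *tangent* is
$$\Gamma'(0)=\sum_ic_i\Theta(w_i).$$
We put $\#\Gamma=2\sum\#w_i$ and $L(\Gamma)=3\sum L(w_i)$.

Note that $\Gamma(0)=1$. For real $\theta$, $\Gamma(\theta)$ is a composition with $\#\Gamma$ stages. If the speed is at most $\kappa$ and $|\theta|\le1/\kappa$, then the total step of $\Gamma(\theta)$ is at most $L(\Gamma)$, even for complex $\theta$.

**Lemma 4.2.** *Suppose that $\Gamma$ has speed at most $\kappa$, and that $\xi L(\Gamma)\le1/4$. Then $\Gamma(\theta)=1+\sum_{k\ge1}\theta^kG_k$ with $\|G_k\|_\xi\le\kappa^k$.*

*Proof.* The map $\Gamma$ is holomorphic near the disc $|\theta|\le1/\kappa$, with values in the complexification of $\mathcal A_\xi$. On this disc $\|\Gamma(\theta)-1\|_\xi\le1$ by Lemma 2.2. The claim is Cauchy's estimate. ∎

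### 4.2. Two Extrapolation Identities

For $1\le p,q\le k$ define
$$\alpha_{k,p}=\frac{(-1)^{p-1}}{kp}\binom kp,\qquad\beta_{k,q}=\frac{(-1)^{k-q}q^k}{k!}\binom kq.$$
We set $\alpha_{k,p}=0$ for $p>k$ and $\beta_{k,q}=0$ for $q>k$. Then $|\alpha_{k,p}|\le2^k$ and $|\beta_{k,q}|\le(2e)^k$.

**Lemma 4.3.** *For every composition $w$ and every $k\ge1$,*
$$(\log w)_k=\sum_{p=1}^k\alpha_{k,p}\,\Theta(w^p)_k.$$

*Proof.* Let $y=\log w$. Since $D$ is a derivation, Duhamel's formula gives
$$\Theta(w^p)=\int_0^pe^{sy}(Dy)e^{-sy}\,ds=\sum_{l\ge0}\frac{p^{l+1}}{(l+1)!}\operatorname{ad}_y^l(Dy).$$
Only the terms with $l<k$ contribute in degree $k$. Thus $\Theta(w^p)_k/p$ is a polynomial in $p$ of degree less than $k$, with constant term $ky_k$. Its $k$th finite difference at $0$ vanishes, and this is the stated identity. ∎

Now fix a composition $w_0$ and variations $\Gamma_1,\dots,\Gamma_j$ with tangents $V_1,\dots,V_j$, allowing $j=0$. Consider the remainder
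$$Y=e^{-V_j}\cdots e^{-V_1}\,w_0^{-1}\,e^{z_1}\tag{4.1}$$
and, for integers $q\ge1$, the compositions
$$X_q=\Gamma_j(-1/q)^q\cdots\Gamma_1(-1/q)^q\,w_0^{-1}\,\Psi(1/q)^q.$$

**Lemma 4.4.** *For every $k\ge1$,*
$$(\log Y)_k=\sum_{q=1}^k\beta_{k,q}(\log X_q)_k.$$

*Proof.* Consider series depending on $\theta$ whose component of degree $0$ is constant, and whose component of each degree $k\ge1$ is a polynomial in $\theta$ of degree less than $k$. This class is closed under sums, products, and formal exponentials and logarithms.

The component of degree $k$ of $\Gamma_i(\theta)$ is a polynomial of degree at most $k$. The same is then true of $\log\Gamma_i(\theta)$, which vanishes at $\theta=0$. So $\theta^{-1}\log\Gamma_i(-\theta)$ belongs to the class and takes the value $-V_i$ at $0$. Likewise $\theta^{-1}\log\Psi(\theta)$ belongs to the class and takes the value $z_1$.

It follows that $(\log X_q)_k=P(1/q)$, where $\deg P<k$ and $P(0)=(\log Y)_k$. The polynomial $q^kP(1/q)$ has degree at most $k$, vanishes at $q=0$, and has $P(0)$ as its coefficient of $q^k$. Its $k$th finite difference at $0$ is therefore $k!\,P(0)$, as required. ∎

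### 4.3. Squaring the Order

The following proposition is the main step.

**Proposition 4.5.** *Suppose that the variations in (4.1) have speed at most $1$, and that $Y\equiv_m1$ for some $m\ge16$. Put*
$$\ell=1+\#w_0+\sum_{i\le j}\#\Gamma_i,\qquad M=1+L(w_0)+\sum_{i\le j}L(\Gamma_i).\tag{4.2}$$
*For every $\rho\in(0,1]$ there is a variation $\Gamma$ of speed at most $\rho^m$, with tangent $V$, such that*
$$e^{-V}Y\equiv_{m^2}1,\qquad\ell+\#\Gamma\le m^{11}\ell,\qquad M+L(\Gamma)\le\rho^{-1}m^{14}M.$$

*Proof.* Let $N=m^2$ and $\Lambda=44N/\rho$, and take $\lambda_i$ and $\mu_{k,i}$ from Lemma 3.1. For $1\le p,q,i\le N$ define
$$w_{p,q,i}=\delta_{\Lambda\lambda_i}(X_q^p),\qquad c_{p,q,i}=\sum_{k=m}^{N-1}\Lambda^{-k}\mu_{k,i}\,\alpha_{k,p}\,\beta_{k,q}.$$
Let $\Gamma$ be the variation with these data, in any order. Using (3.1), Lemma 4.3 and Lemma 4.4 in turn, we find
$$V\equiv_N\sum_{k=m}^{N-1}\sum_{p,q}\alpha_{k,p}\beta_{k,q}\,\Theta(X_q^p)_k=\sum_{k=m}^{N-1}\sum_q\beta_{k,q}(\log X_q)_k=\sum_{k=m}^{N-1}(\log Y)_k.$$
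Since $\log Y\equiv_m0$, this says that $V\equiv_N\log Y$. Hence $e^{-V}Y\equiv_N1$.

Because $4e<11$, we have
$$|c_{p,q,i}|\le2\sum_{k\ge m}(11N/\Lambda)^k=2\sum_{k\ge m}(\rho/4)^k\le\rho^m.$$

Finally, $\#X_q\le q\ell$, and the hypothesis on the speeds gives $L(X_q)\le qM$. Each of the $N^3$ compositions $w_{p,q,i}$ therefore has at most $N^2\ell$ stages and total step at most $\Lambda N^2M$. Consequently
$$\#\Gamma\le2m^{10}\ell,\qquad L(\Gamma)\le132\rho^{-1}m^{12}M.$$
The stated bounds follow because $m\ge16$. ∎

## 5. Computing the Exponential to High Precision

Three applications of Proposition 3.3 give a composition $w_0\equiv_{16}e^{z_1}$ with at most $24^3\cdot2^{12}$ stages. We fix it and put
$$\ell_0=1+\#w_0\le4^{13},\qquad M_0=1+L(w_0),\qquad\eta_*(r)=(4M_0)^{-6}(2r+2)^{-168}.$$

**Theorem 5.1.** *For every real $r\ge1$ and every $0<\eta\le\eta_*(r)$, there is an $\eta$-admissible composition $W$ such that*
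$$\|W-e^{z_1}\|_\eta\le\eta^r\qquad\text{and}\qquad\#W\le\ell_0\,r^{116}.$$

*Proof.* We use induction on $\lfloor\log_2r\rfloor$. Let $m_j=4^{2^j}$ for $j\ge0$. Then
$$m_1=16,\qquad m_{j+1}=m_j^2,\qquad m_1\cdots m_j\le m_j^2,\qquad\sum_{j\ge0}m_j^{-1}\le\tfrac13.$$
Let $J$ be the number of indices $j\ge1$ with $m_j<2r+2$. Then $J\le r$ and $m_J\le2r+2\le m_{J+1}$. For $r\le7$ we have $J=0$, and the argument below makes no use of the induction hypothesis.

*Step 1: a factorisation.* The series $Y_0=w_0^{-1}e^{z_1}$ satisfies $Y_0\equiv_{m_1}1$. For $j=1,\dots,J$, apply Proposition 4.5 to $Y_{j-1}$ with $m=m_j$ and $\rho=\eta^{1/m_{j-1}}$. We obtain a variation $\Gamma_j$, with tangent $V_j$ and speed at most
$$\kappa_j=\eta^{m_{j-1}}\le\eta,$$
such that $Y_j=e^{-V_j}Y_{j-1}\equiv_{m_{j+1}}1$. Thus
$$e^{z_1}=w_0\,e^{V_1}\cdots e^{V_J}\,Y_J.\tag{5.1}$$
Let $M_J$ be the quantity $M$ of (4.2) for $\Gamma_1,\dots,\Gamma_J$. The bounds of Proposition 4.5 multiply to give
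$$\#\Gamma_j\le\ell_0m_j^{22}=\ell_0m_{j-1}^{44},\qquad M_J\le M_0\,\eta^{-1/3}(2r+2)^{28}.\tag{5.2}$$
Put $\xi=\eta^{1/2}$. The choice of $\eta_*(r)$ ensures that $\xi M_J\le1/4$.

*Step 2: the remainder.* Lemma 4.2 gives $\|V_j\|_\xi\le\kappa_j\le\eta$. Together with Lemma 2.2 this shows that
$$\|Y_J\|_\xi\le\exp\big(J\eta+2\xi L(w_0)+\xi\big)\le\exp\big(r\eta+\tfrac12\big)\le2.$$
The constant term of $Y_J$ is $1$, so $\|Y_J-1\|_\xi\le1$. By (2.1),
$$\|Y_J-1\|_\eta\le\eta^{m_{J+1}/2}\le\eta^{r+1}.\tag{5.3}$$

*Step 3: the exponentials.* For $1\le j\le J$ let $r_j=(r+1)/m_{j-1}$. Since $m_{j-1}^2<2r+2$ and $m_{j-1}\ge4$, we have
$$2\le r_j\le\frac{2r}{m_{j-1}}\le\frac r{\sqrt{m_{j-1}}}\le\frac r2.\tag{5.4}$$
Also $\kappa_j\le\eta\le\eta_*(r_j)$. The induction hypothesis supplies a $\kappa_j$-admissible composition $W_j$ with
$$\|W_j-e^{z_1}\|_{\kappa_j}\le\kappa_j^{r_j}=\eta^{r+1},\qquad\#W_j\le\ell_0r_j^{116}.$$

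By Lemma 4.2, the $k$th Taylor coefficient of $\Gamma_j$ has norm at most $\kappa_j^k$ in the Banach algebra $\mathcal A_\eta$. We may therefore apply item 2 of Lemma 2.2 to $W_j$ and the curve $\Gamma_j$. It shows that $E_j=W_j[\Gamma_j]$ satisfies
$$\|E_j-e^{V_j}\|_\eta\le\eta^{r+1}.\tag{5.5}$$
Now $E_j$ is a product of $\#W_j$ factors $\Gamma_j(\theta)^{\pm1}$, with $\theta$ real and $|\theta|\le1/(4\kappa_j)$. It is therefore a composition with $\#W_j\,\#\Gamma_j$ stages, each having a step of modulus at most $L(\Gamma_j)\le M_J$.

*Step 4: conclusion.* Define $W=w_0E_1\cdots E_J$. It is $\eta$-admissible because $\eta M_J\le1/4$.

We have $\|w_0\|_\eta\le2$, and the norms of $E_j$ and $e^{V_j}$ in $\mathcal A_\eta$ are at most $e^{2\eta}$. Compare $W$ with (5.1) one factor at a time, using (5.3) and (5.5). This gives
$$\|W-e^{z_1}\|_\eta\le2e^{2J\eta}(J+1)\,\eta^{r+1}\le\eta^r.$$

If $J=0$ then $\#W\le\ell_0$. Otherwise $r>7$, and (5.2) and (5.4) give
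$$\#W\le\ell_0+\sum_{j=1}^J\ell_0m_{j-1}^{44}\cdot\ell_0r^{116}m_{j-1}^{-58}\le\ell_0+\ell_0r^{116}\cdot4^{13}\sum_{j\ge0}m_j^{-14}.$$
Since $4^{13}\sum_{j\ge0} m_j^{-14}<1/2$, this is at most $\ell_0r^{116}$. ∎

We can now prove the bound (1.3). From here on, $C$ denotes an absolute constant.

**Corollary 5.2.** *Let $d\ge1$, $\tau\ge1$ and $0<\varepsilon\le1/2$. There are indices $j_1,\dots,j_K$ and real numbers $a_1,\dots,a_K$, depending only on $d$, $\tau$ and $\varepsilon$, with*
$$K\le C\,d\,\tau\log^{284}(\tau/\varepsilon),$$
*which have the following property. For all elements $A_1,\dots,A_d$ of a Banach algebra with $\sum\|A_j\|\le\tau$,*
$$\big\|e^{a_1A_{j_1}}\cdots e^{a_KA_{j_K}}-e^{A_1+\dots+A_d}\big\|\le\varepsilon e^\tau.$$
*If the $A_j$ are skew-adjoint operators on a Hilbert space, the error is at most $\varepsilon$.*

*Proof.* Put
$$r=1+\log_2(2\tau/\varepsilon),\qquad\nu=\lceil\tau/\eta_*(r)\rceil,\qquad\eta=\tau/\nu,$$
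and take $W$ from Theorem 5.1. Let $A=\sum A_j$. The curve $G(h)=e^{hA_1/\nu}\cdots e^{hA_d/\nu}$ has $G_1=A/\nu$ and $\|G_k\|\le\eta^k/k!$. Lemma 2.2 gives
$$\|W[G]-e^{A/\nu}\|\le\eta^r,\qquad\text{and}\qquad\nu\eta^r=\tau\eta^{r-1}\le\varepsilon/2.$$

Our formula is $W[G]^\nu$, which has at most $d\nu\ell_0r^{116}\le Cd\tau r^{284}$ factors. By telescoping, its error is at most
$$\nu\eta^r(e^\eta+\eta^r)^{\nu-1}\le\tfrac\varepsilon2e^{\tau+\varepsilon/2}\le\varepsilon e^\tau.$$
In the skew-adjoint case all the factors are unitary, and the error is at most $\nu\eta^r$. ∎

**Remark 5.3.** The construction is explicit. Once $w_0$ is fixed, the steps of $W$ are obtained by arithmetic operations from Chebyshev nodes and rational powers of $\eta$. Some steps are negative, as in Suzuki's formulae. The composition $W$ depends on $\eta$ and satisfies the order conditions only approximately. For this reason Theorem 5.1 does not supersede Theorem 3.4.

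## 6. Examples and Applications

### 6.1. Lower Bounds

The first bound is the argument of [2, 3], specialised to product formulae.

**Example 6.1.** Let $B$ be the symmetric tridiagonal matrix of size $n+1$ with zero diagonal and entries
$$B_{j-1,j}=\tfrac12\sqrt{j(n+1-j)},\qquad1\le j\le n.$$
This is the restriction to symmetric states of half the sum of the Pauli $X$ matrices of $n$ qubits. Hence the $(n,0)$ entry of $e^{-iB/n}$ has modulus $\sin^n(1/(2n))$.

Write $-iB/n=A_1+A_2$ by separating odd and even $j$. Both parts have norm at most $1/2$, and their exponentials are tridiagonal. A product of fewer than $n$ such exponentials has $(n,0)$ entry zero. So for $d=2$ and $\tau=1$, any formula as in Corollary 5.2 needs at least a constant times $\log(1/\varepsilon)/\log\log(1/\varepsilon)$ factors as $\varepsilon\to0$.

For exact order we adapt the usual lower bound on the number of nodes of a cubature rule [18].

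**Proposition 6.2.** *A real product formula of order at least $n\ge1$ in two operators has more than $n(n+2)/8$ factors.*

*Proof.* A formula with $K$ factors describes an axis path $\gamma$ from $(0,0)$ to $(1,1)$. Its signature agrees with that of the diagonal up to level $n$. By the shuffle identity, $\int g(x,y)\,dx$ has the same value on both paths for every polynomial $g$ of degree less than $n$.

Let $s=\lfloor(n-1)/2\rfloor$, and suppose that $K-1<\binom{s+2}2$. Then some non-zero polynomial $Q$ of degree at most $s$ vanishes at all the vertices of $\gamma$ off the diagonal. After removing factors $x-y$, we may assume that $Q(t,t)\not\equiv0$.

The polynomial $f=(x-y)Q^2$ has degree at most $n$ and vanishes at every vertex, so $\int_\gamma\partial_xf\,dx=0$. Along the diagonal the same integral is $\int_0^1Q(t,t)^2\,dt>0$, a contradiction. Hence $K>\binom{s+2}2\ge n(n+2)/8$. ∎

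### 6.2. Applications in Quantum Simulation

For a system of many particles, the parameter $\tau$ of Corollary 5.2 grows with the size of the system. Product formulae of fixed order largely avoid this, because their errors are governed by commutators [6, 7]. We show that our formulae retain this advantage under the following standard hypothesis.

**Condition 1.** The Hamiltonian $H=\sum_Xh_X$ acts on $n$ qubits. Each self-adjoint term $h_X$ acts on a set $X$ of at most $q$ qubits, and $\sum_{X\ni v}\|h_X\|\le g$ for every qubit $v$. The terms are partitioned into $d$ groups, with sums $H_1,\dots,H_d$.

**Theorem 6.3.** *Assume Condition 1. Let $t\in\mathbb R$, $\tau=\max(1,qg|t|)$ and $0<\varepsilon\le1/2$. There is a product $P$ of at most*
$$C\,d\,\tau\log^{401}(n\tau/\varepsilon)$$
*operators $e^{-iaH_j}$, with $a$ real, such that $\|P-e^{i\varphi}e^{-itH}\|\le\varepsilon$ for some real $\varphi$. The formula depends only on $n,d,q,g,t$ and $\varepsilon$.*

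*Proof.* Let $r$ be a positive integer, put $\eta=\eta_*(r)$, and take $W$ from Theorem 5.1. Set
$$R=\ell_0r^{116}/\eta\ge\max\big(L(W),1/\eta\big),\qquad\nu=\lceil4\tau rR\rceil,\qquad A_j=-itH_j/\nu.$$
Write $\mathcal L_j=[A_j,\cdot\,]$, and $\mathcal L_I=\mathcal L_{j_1}\cdots\mathcal L_{j_k}$ for $I=(j_1,\dots,j_k)$.

Let $O$ be a Pauli matrix on one qubit. After $l$ commutators with terms $h_X$, its support has at most $q(l+1)$ qubits, and only terms meeting this support contribute to the next commutator. Therefore
$$\sum_{|I|=k}\|\mathcal L_IO\|\le(2\tau/\nu)^kk!\le(2R)^{-k}\qquad\text{for }k\le r.\tag{6.1}$$

Let $\gamma$ be the axis path in $\mathbb R^d$ obtained from $W$ by replacing $\Psi(h)$ with the sequence of moves $he_1,\dots,he_d$, and $\Psi(h)^{-1}$ with its reversal. Let $\sigma$ be the segment from $0$ to $(1,\dots,1)$. Each coordinate of either path has total variation at most $R$.

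Denote the coordinates of their signatures by $S(\cdot)^I$. Under the substitution $\Psi(h)\mapsto e^{he_1}\cdots e^{he_d}$, every monomial in the $z_k$ becomes a tensor whose coordinates lie in $[0,1]$. Hence
$$|S(\gamma)^I-S(\sigma)^I|\le\|(W-e^{z_1})_k\|\le\eta^{r-k}\qquad\text{for }|I|=k.\tag{6.2}$$

Along either path $x$, solve $d\Phi=\Phi\sum_j\mathcal L_j\,dx^j$ starting from the identity. Every $\Phi_s$ is conjugation by a unitary, and so is an isometry. The final value is conjugation by $P_1=W[G]$ for $\gamma$, where $G(h)=e^{hA_1}\cdots e^{hA_d}$, and by $U=e^{-itH/\nu}$ for $\sigma$. Iterating the equation $r$ times, we see that the final value sends $O$ to
$$\sum_{|I|<r}S(x)^I\mathcal L_IO+\sum_{|I|=r}\int_{s_1<\dots<s_r}\Phi_{s_1}(\mathcal L_IO)\,dx^{j_1}_{s_1}\cdots dx^{j_r}_{s_r}.$$
By (6.1) the second sum has norm at most $R^r(2R)^{-r}=2^{-r}$. Combining this with (6.2) gives
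$$\|P_1OP_1^{-1}-UOU^{-1}\|\le2\cdot2^{-r}+\sum_{k<r}\eta^{r-k}(2R)^{-k}\le4\cdot2^{-r}=:\beta.$$

It follows that $Z=U^{-1}P_1$ satisfies $\|[Z,O]\|\le\beta$ for every one-qubit Pauli matrix $O$. So $\|QZQ-Z\|\le n\beta$ for every tensor product $Q$ of Pauli matrices and identities. The average of $QZQ$ over all such $Q$ is a scalar $\zeta$. Thus $\|Z-\zeta\|\le n\beta$ and $1-n\beta\le|\zeta|\le1$, which shows that $Z$ is within $2n\beta$ of a scalar of modulus one.

Consequently $P=P_1^\nu$ is within $8n\nu2^{-r}$ of $e^{-itH}$, up to a phase. Since $\nu\le C\tau r^{285}$, this error is at most $\varepsilon$ when $r=\lceil2\log_2(n\tau/\varepsilon)+c\rceil$ for a sufficiently large absolute constant $c$. The number of factors is at most $d\nu\ell_0r^{116}\le Cd\tau r^{401}$. ∎

**Example 6.4.** Suppose that $H$ is a sum of two-qubit terms of norm at most one, placed on the edges of a graph of bounded degree with $n$ vertices. A proper edge colouring divides the terms into a bounded number of groups, and each $e^{-iaH_j}$ is then a single layer of two-qubit gates. For $t\ge1$, Theorem 6.3 gives a circuit of depth $t\,\mathrm{polylog}(nt/\varepsilon)$ with $nt\,\mathrm{polylog}(nt/\varepsilon)$ gates. It uses no ancillas, and every gate is the exponential of a term of $H$.

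For comparison, a product formula of fixed order $p$ gives $O(nt\,(nt/\varepsilon)^{1/p})$ gates [6, 7], and the polylogarithmic bound of [13] relies on the geometry of a Euclidean lattice. The Solovay–Kitaev theorem [11] also yields products of polylogarithmic length, but these depend on the matrices involved, and its constants depend on the dimension $2^n$.

## References

[1] W. Auzinger, O. Koch and M. Thalhammer. Defect-based local error estimators for splitting methods, with application to Schrödinger equations, Part I. *J. Comput. Appl. Math.* 236 (2012).

[2] D. W. Berry, G. Ahokas, R. Cleve and B. C. Sanders. Efficient quantum algorithms for simulating sparse Hamiltonians. *Comm. Math. Phys.* 270 (2007).

[3] D. W. Berry, A. M. Childs, R. Cleve, R. Kothari and R. D. Somma. Exponential improvement in precision for simulating sparse Hamiltonians. *Proc. STOC* (2014).

[4] S. Blanes, F. Casas and A. Murua. Splitting methods for differential equations. *Acta Numer.* 33 (2024).

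[5] T. Cass, T. Lyons and X. Xu. General signature kernels. arXiv:2107.00447 (2021).

[6] A. M. Childs and Y. Su. Nearly optimal lattice simulation by product formulas. *Phys. Rev. Lett.* 123 (2019).

[7] A. M. Childs, Y. Su, M. C. Tran, N. Wiebe and S. Zhu. Theory of Trotter error with commutator scaling. *Phys. Rev. X* 11 (2021).

[8] A. M. Childs and N. Wiebe. Hamiltonian simulation using linear combinations of unitary operations. *Quantum Inf. Comput.* 12 (2012).

[9] S. A. Chin. Multi-product splitting and Runge–Kutta–Nyström integrators. *Celestial Mech. Dynam. Astronom.* 106 (2010).

[10] C.-H. Cho, D. W. Berry and M.-H. Hsieh. Doubling the order of approximation via the randomized product formula. *Phys. Rev. A* 109 (2024).

[11] C. M. Dawson and M. A. Nielsen. The Solovay–Kitaev algorithm. *Quantum Inf. Comput.* 6 (2006).

[12] F. Fer. Résolution de l'équation matricielle $dU/dt=pU$ par produit infini d'exponentielles matricielles. *Bull. Cl. Sci. Acad. Roy. Belg.* 44 (1958).

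[13] J. Haah, M. B. Hastings, R. Kothari and G. H. Low. Quantum algorithm for simulating real time evolution of lattice Hamiltonians. *Proc. FOCS* (2018).

[14] S. Lloyd. Universal quantum simulators. *Science* 273 (1996).

[15] G. H. Low and I. L. Chuang. Optimal Hamiltonian simulation by quantum signal processing. *Phys. Rev. Lett.* 118 (2017).

[16] G. H. Low, V. Kliuchnikov and N. Wiebe. Well-conditioned multiproduct Hamiltonian simulation. arXiv:1907.11679 (2019).

[17] R. I. McLachlan and G. R. W. Quispel. Splitting methods. *Acta Numer.* 11 (2002).

[18] A. H. Stroud. *Approximate Calculation of Multiple Integrals.* Prentice-Hall, 1971.

[19] M. Suzuki. Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations. *Phys. Lett. A* 146 (1990).

[20] H. F. Trotter. On the product of semi-groups of operators. *Proc. Amer. Math. Soc.* 10 (1959).

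[21] J. D. Watson and J. Watkins. Exponentially reduced circuit depths using Trotter error mitigation. arXiv:2408.14385 (2024).

[22] H. Yoshida. Construction of higher order symplectic integrators. *Phys. Lett. A* 150 (1990).
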